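\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{mainresult}{Main Result}
\newtheorem*{mainlemma}{Main Lemma}
\newtheorem*{maincorollary}{Main Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\MCSP}{\mathsf{MCSP}}
\newcommand{\UMCSP}{\mathsf{MCSP}_\infty}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\coNP}{\mathsf{coNP}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cU}{\mathcal{U}_\infty}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Enc}{\mathrm{Enc}}
\newcommand{\Read}{\mathrm{Read}}
\newcommand{\grp}{\mathrm{grp}}
\newcommand{\pos}{\mathrm{pos}}

\title{Total MCSP for Unbounded Fan-in Circuits is NP-Hard}
\author{Claude}
\date{Autonomous unpublished manuscript}

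\begin{document}
\maketitle

\begin{abstract}
The Minimum Circuit Size Problem ($\MCSP$) is $\NP$-hard under randomized reductions for multi-output functions (Ilango, Loff, and Oliveira, 2020) and for partial functions (Hirahara, 2022). For total, single-output functions and circuits of unrestricted depth, $\NP$-hardness has been known only with a random oracle or under unproven assumptions.

We prove it unconditionally for circuits of unbounded fan-in. Given a truth table of length $N$, it is $\NP$-hard under randomized polynomial-time many-one reductions to compute the minimum number of AND and OR gates in a circuit for it, even within additive error $N^{1/100}$. Negations are free, and depth and fan-out are arbitrary. The same holds for NAND circuits and for NOR circuits with every gate counted. The reduction has one-sided error, so the problem is in $\coNP$ if and only if $\NP=\coNP$.

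The main step is a structure theorem: circuits whose size is close to the counting bound behave like succinct data structures with few probes per query. We combine it with a linear code, built from Label Cover, that admits such a data structure in the satisfiable case and not in the far-from-satisfiable case. $\NP$-hardness for fan-in two remains open.
\end{abstract}

\section{Introduction}

The circuit complexity of a Boolean function depends on a choice of basis and of size measure. This work uses the basis $\cU$ of AND and OR gates of arbitrary fan-in together with NOT gates. The size of a circuit is its number of AND and OR gates, and $CC(f)$ is the least size of a circuit computing $f$. This is the unbounded fan-in form of the DeMorgan basis, a classical model \cite{Weg91,Ser20} that is polynomially equivalent to fan-in two circuits. We write $\UMCSP$ for the \emph{Minimum Circuit Size Problem} \cite{KC00} over this basis:
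\begin{quote}
Given the truth table of $f:\{0,1\}^n\to\{0,1\}$, of length $N=2^n$, and an integer $\theta$, is $CC(f)\le\theta$?
\end{quote}

The problem is in $\NP$. Whether circuit minimization is $\NP$-hard has been asked since the beginning of the theory of $\NP$-completeness \cite{Tra84,KC00}. Unconditional answers have come either from restricting the circuits, for instance to DNFs \cite{Mas79}, or from generalizing the input to multi-output or partial functions \cite{ILO20,Hir22}.

Carmosino, Dang, and Jackman \cite{CDJ26} examined a route to total functions that starts from Ilango's proof that partial $\MCSP$ is hard under the Exponential Time Hypothesis (ETH) \cite{Ila20}. The route needs a base function whose optimal circuits are both well understood and varied enough to encode a hard problem. They showed that XOR does not qualify, and pointed out how few explicit functions have tight circuit bounds at all.

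We use a \emph{random} function in this role. Over $\cU$, the counting bound can be matched up to a very small additive term. We show that coming so close to the counting bound forces enough structure on a circuit to support a reduction.

\subsection{Our Results and Contributions}

\begin{mainresult}
There is a randomized polynomial-time algorithm that maps a CNF formula $\varphi$ to the truth table of a total Boolean function $F$, of length $N$, and an integer $\theta$, such that
\begin{enumerate}
\item if $\varphi$ is satisfiable, then $CC(F)\le\theta$ with probability $1$, and
\item if $\varphi$ is unsatisfiable, then $CC(F)>\theta+N^{1/100}$ with probability at least $1-2^{-N^{1/100}}$.
\end{enumerate}
The same holds for circuits of unbounded fan-in NOR gates, and for circuits of unbounded fan-in NAND gates, with all gates counted.
\end{mainresult}

Counting alone cannot prove the second item, because the entropy of $F$ does not reveal whether $\varphi$ is satisfiable. The additional lower bound comes from the following fact. Circuits with $S$ gates compute roughly $2^{\binom S2}$ functions, which is one bit for each possible wire between two gates.

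\begin{mainlemma}[Informal; see Theorem~\ref{thm:structure} and Lemma~\ref{lem:certificate}]
Suppose $2^{\binom S2-\Delta S}$ functions have circuits of size $S$, where $n+\log S\le\Delta\ll S$. Then a large subfamily has circuits that differ only in which wires are present. Moreover, there is a set containing most of the possible wires such that each value of each function is certified by $O(\Delta\log S)$ wires of this set, together with the wires outside it.
\end{mainlemma}

The Main Result settles several other questions about the problem.

\begin{maincorollary}\leavevmode
\begin{enumerate}
\item $\NP\subseteq\mathsf{ZPP}^{\UMCSP}$. Hence $\UMCSP$ is in $\mathsf{BPP}$, or in $\mathsf{P/poly}$, if and only if all of $\NP$ is.
\item $\UMCSP\in\coNP$ if and only if $\NP=\coNP$.
\item Under randomized ETH, there is $\eta>0$ such that $\UMCSP$ has no $2^{O(N^\eta)}$-time algorithm.
\end{enumerate}
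\end{maincorollary}

By the second item, unless $\NP=\coNP$, no proof system has proofs of all true $\cU$ circuit lower bounds of length polynomial in the truth table.

\subsection{Related Work}

\paragraph{Hardness of $\MCSP$ Variants.}
Minimization from total truth tables is $\NP$-hard for DNFs \cite{Mas79} and OR-AND-MOD circuits \cite{HOS18}, and for constant-depth formulas under randomized quasipolynomial-time reductions \cite{Ila20}. It is ETH-hard for DeMorgan formulas \cite{Ila21}. For general circuits, the closest results are those on multi-output and partial functions \cite{ILO20,Hir22}, and two results on total functions. Ilango \cite{Ila23} proved hardness for circuits with access to a random oracle. Hirahara and Ilango \cite{HI25} proved hardness under quasipolynomial-time reductions, assuming subexponentially secure non-interactive witness indistinguishable proofs and two circuit lower bounds. Recently, Gajulapalli \cite{Gaj26} gave an approximate search-to-decision reduction for $\MCSP$ and proved $\Sigma_2^{\mathsf P}$-completeness when the input is a circuit.

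To our knowledge, the Main Result is the first unconditional $\NP$-hardness theorem for total, single-output truth tables in a Boolean circuit model with unrestricted depth, fan-out, and negation. It is consistent with the known obstacles. Those of \cite{KC00,MW17} concern deterministic reductions, and that of \cite{MP24} concerns much larger approximation gaps.

\paragraph{Sources of the Techniques.}
Almost all functions need $(\sqrt2+o(1))2^{n/2}$ gates over $\cU$, and this many suffice. The result goes back to Nechiporuk \cite{Nec62}; Sergeev \cite{Ser20} gave a simpler proof. The principle that each pair of gates holds one bit comes from that work. Our lower bound adapts the erasure argument of G\'al and Miltersen for succinct data structures \cite{GM07}. We linearize Label Cover as Arora, Babai, Stern, and Sweedyk do \cite{ABSS97}. Our use of shifted labelings resembles their use in the hardness of coloring \cite{FK98}, and the hardness of finding sparse bases was studied in \cite{GN10}. The only nontrivial results we use without proof are the hardness of Label Cover \cite{DS14,MR10} and explicit asymptotically good codes \cite{Jus72}.

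\subsection{Discussion and Future Directions}

\paragraph{A Remark on Bases.}
Exact minimization is sensitive to the model, and no reductions between the usual variants are known. We do \emph{not} prove hardness for the fan-in two bases of \cite{CDJ26}, or for the measure that counts wires. Our proof spends $O(n+\log S)$ bits of side information on each gate. This is negligible for a $\cU$ gate, which holds about $S/2$ bits on average. A binary gate holds only about $\log S$ bits.

\paragraph{Future Directions.}
Fan-in two is the main remaining case. A nearer target is unbounded fan-in $\{\land,\lor,\neg\}$ circuits in which NOT gates are charged. It would also be interesting to improve our additive gap to a constant factor.

\subsection{Proof Techniques}

\subsubsection{Storing One Bit per Pair of Gates}
Arrange $s$ NOR gates in a sequence, and let the presence or absence of a wire from gate $a$ to a later gate $w$ record a bit. A small control circuit forces all but a few gates to $0$. If only $a$ and $w$ are left, then $w$ outputs the stored bit. Several bits $(a,w_1),(a,w_2),\dots$ can be read at once, provided we give up the wires among $w_1,w_2,\dots$. If each gate is read alongside $O(B)$ others on average, we lose $O(Bs)$ bits, which is the capacity of only $O(B)$ gates.

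\subsubsection{The Structure of Nearly Full Circuits}
Suppose an AND gate outputs $1$ on two inputs. It cannot read any earlier gate that distinguishes them. If there are $d$ such gates, naming the two inputs costs $2n$ bits and saves $d$ bits. So in a circuit near the counting bound, a typical gate outputs $1$ only when the earlier gates are close to one fixed pattern. We deduce that few wires matter on any one input.

\subsubsection{A Code That Hides a Sparse Basis}
From a Label Cover instance we build a linear code of dimension $B^2$. The function $F$ lists many independent random codewords. A satisfying labeling gives a basis in which each coordinate is a parity of $O(B)$ stored bits, so $F$ needs only $O(B\log s)$ gates beyond the $s$ storage gates. If the instance has value at most $1/\gamma$, then changing the message part of a codeword changes an $\Omega(\gamma/B)$ fraction of its coordinates. The Main Lemma then forces $\Omega(\gamma B/\log^2 s)$ additional gates. A polylogarithmic $\gamma$ separates the cases.

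\subsubsection{Paper Outline}
Section~\ref{sec:reduction} gives the reduction and derives our results from its completeness and soundness. Appendix~\ref{app:circuits} fixes notation for circuits. Appendix~\ref{app:structure} proves the Main Lemma, and Appendix~\ref{app:lower} turns it into a lower bound. These three appendices are independent of Section~\ref{sec:reduction}. Appendix~\ref{app:sound} proves soundness. Appendix~\ref{app:complete} proves completeness and needs only Section~\ref{sec:reduction}. Logarithms are base two.

\section{An Explicit Reduction from Label Cover to $\UMCSP$}\label{sec:reduction}

\subsection{Label Cover and Pseudo-Labelings}

A \emph{Label Cover} instance is a bipartite multigraph with sides $U$ and $V$, an alphabet $\Sigma$, and a partial map $\pi_e:\Sigma\to\Sigma$ for each edge $e$. A labeling $\lambda:U\cup V\to\Sigma$ satisfies $e=(u,v)$ if $\pi_e(\lambda(u))=\lambda(v)$. The \emph{value} is the largest fraction of edges satisfied by a labeling.

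\begin{theorem}[Dinur and Steurer \cite{DS14}, building on \cite{MR10}]\label{thm:lc}
For every constant $c>0$, given a Label Cover instance of size $m$ with alphabet size at most $m$, it is $\NP$-hard to distinguish value $1$ from value at most $(\log m)^{-c}$.
\end{theorem}

Apply this with $c=5$.\footnote{Edge weights, which \cite{DS14} allow, can be removed. If there are $k$ edges and the weights sum to $1$, replace an edge of weight $w$ by $\lfloor 2kw\rfloor$ copies. This preserves value $1$ and at most doubles the value.} Delete isolated vertices, and increase $m$ by a constant factor to a power of two that bounds the numbers of vertices, edges, and labels. Pad the alphabet to $\Sigma=\mathbb Z_m$, leaving every $\pi_e$ undefined on the new labels. For large $m$, the value is now either $1$ or at most $1/\gamma$, where
\[
\gamma=(\log m)^4 .
\]
We assume throughout that $m$ exceeds a sufficiently large constant. Smaller instances are solved directly and mapped to a fixed output with the right answer.

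\begin{definition}[Pseudo-Labeling]\label{def:pseudo}
A \emph{pseudo-labeling} is a map $f:U\times\Sigma\to\FF_2$ such that
\begin{enumerate}
\item $f(u,\alpha)=0$ whenever $\pi_e(\alpha)$ is undefined for some edge $e$ at $u$,
\item the sum $\beta(f)=\sum_\alpha f(u,\alpha)$ is the same for all $u\in U$, and
\item for each $v\in V$ and $\alpha'\in\Sigma$, the sum $\sum_{\alpha:\pi_e(\alpha)=\alpha'}f(u,\alpha)$ is the same for all edges $e=(u,v)$ at $v$.
\end{enumerate}
\end{definition}

Pseudo-labelings form a vector space $Z$ of dimension at most $m^2$, and $\beta$ is linear. Put $Z_0=\ker\beta$. If $\lambda$ satisfies every edge, its indicator $f^\lambda(u,\alpha)=[\lambda(u)=\alpha]$ lies in $Z$ and has $\beta(f^\lambda)=1$. So if $Z_0=Z$, the reduction outputs a fixed no-instance. From now on $Z_0\ne Z$.

\subsection{Records and Queries}

Set
\[
B=m^5,\qquad h=\gamma\log B,\qquad \kappa=h\cdot\dim Z_0,\qquad s=B^{40},
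\]
and note that $m\kappa\le B$. We use two standard objects, both constructible in polynomial time.
\begin{itemize}
\item For each length $\ell$, a linear map $\Enc:\FF_2^\ell\to\FF_2^{c_0\ell}$ that sends each nonzero vector to one with at least a $\delta_0$ fraction of ones. Here $c_0$ and $\delta_0>0$ are absolute constants \cite{Jus72}.
\item A matrix $\Phi\in\FF_2^{h\times(B-\kappa)}$ in which any $\gamma$ columns are linearly independent. Take the Vandermonde columns $(1,x,\dots,x^{\gamma-1})$ for distinct $x\in\FF_B$, written in a basis over $\FF_2$.
\end{itemize}

The \emph{grid} has $B$ rows and $B$ columns. Rows are indexed by pairs $(\rho,c)\in[B/m]\times\mathbb Z_m$, and the $m$ rows with a given $\rho$ form \emph{band} $\rho$. The first $B-\kappa$ columns are \emph{message columns}. The other $\kappa$ are \emph{auxiliary columns}.

\begin{definition}[Record]
A \emph{record} assigns to each row $(\rho,c)$ a vector $b^{\rho,c}\in\FF_2^{B-\kappa}$ and pseudo-labelings $f_1^{\rho,c},\dots,f_h^{\rho,c}$ such that
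\[
\beta(f_j^{\rho,c})=(\Phi b^{\rho,c})_j\qquad\text{for all } j\in[h].
\]
Its \emph{message} is the tuple of all $b^{\rho,c}$. The vector space of records is denoted $\cV$.
\end{definition}

Given the message, each $f_j^{\rho,c}$ ranges over a coset of $Z_0$. Thus each message belongs to exactly $2^{B\kappa}$ records, and $\dim\cV=B^2$.

\begin{definition}[Query]
A \emph{query} is a pair $(q_1,q_2)$ naming one of the following linear forms on $\cV$.
\begin{enumerate}
\item A \emph{column query} has $q_1=i\in[B-\kappa]$ and $q_2=y\in[c_0B]$. Its answer is bit $y$ of
\[
\Enc\big((b_i^{\rho,c})_{\rho,c}\big).
\]
\item A \emph{band query} has $q_1=\rho$ and $q_2=(e,\alpha,y)$, where $e=(u,v)$ is an edge, $\alpha\in\Sigma$, and $y\in[c_0mh]$. Its answer is bit $y$ of
\[
\Enc\big((f_j^{\rho,c}(u,\alpha+c))_{c\in\mathbb Z_m,\ j\in[h]}\big).
\]
\end{enumerate}
The two kinds of query use disjoint sets of names for $q_1$, and likewise for $q_2$.
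\end{definition}

There are at most $c_0m^3h\le B$ triples $(e,\alpha,y)$. So each of $q_1$ and $q_2$ takes $O(B)$ values.

A \emph{window} is one of the following sets of grid positions: a message column, or the message positions of one row together with all auxiliary positions of its band. Two distinct positions \emph{conflict} if some window contains both. There are at most $B$ windows of each kind, of sizes $B$ and at most $2B$ respectively. Hence at most $3B^3$ pairs conflict.

\subsection{The Truth Table}

An \emph{address} is an integer $a\in\{0,\dots,s-1\}$, written with $\log s$ bits. Its \emph{group} is $\grp(a)=\lfloor a/B^2\rfloor$. Its last $2\log B$ bits name a row and a column, and so a grid position $\pos(a)$. The reduction samples, independently and uniformly,
\begin{itemize}
\item a record $X_{a,g}\in\cV$ for each address $a$ and each group $g>\grp(a)$, and
\item a bit $Y_{a,a'}$ for each pair $a<a'$ in the same group whose positions do not conflict.
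\end{itemize}
For conflicting pairs in the same group it sets $Y_{a,a'}=1$. It then outputs the truth table of
\[
F(a,a',q_1,q_2)=
\begin{cases}
\text{the answer to $(q_1,q_2)$ on } X_{a,\grp(a')} & \text{if $\grp(a)<\grp(a')$ and $(q_1,q_2)$ is a query,}\\
Y_{a,a'} & \text{if $\grp(a)=\grp(a')$ and $a<a'$,}\\
0 & \text{otherwise.}
\end{cases}
\]
All arguments are written in binary. So $F$ has $n=82\log B+O(1)$ variables and $N\le B^{100}$. The sampling uses only Gaussian elimination and fair coins, and the reduction runs in polynomial time.

\begin{theorem}[Completeness]\label{thm:complete}
There is an absolute integer constant $c_1$ such that, if the instance has value $1$, then always $CC(F)\le s+c_1B\log s$. The same bound holds for NOR circuits and for NAND circuits.
\end{theorem}

\begin{theorem}[Soundness]\label{thm:sound}
For every positive integer $C$ and all sufficiently large $m$, if the instance has value at most $1/\gamma$, then $\Pr[CC(F)\le s+CB\log s]\le2^{-B}$.
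\end{theorem}

\begin{proof}[Proof of the Main Result]
Apply Theorem~\ref{thm:lc} and then the reduction above, with $\theta=s+c_1B\log s$. Theorem~\ref{thm:complete} gives the first item. Theorem~\ref{thm:sound} with $C=c_1+1$ gives the second, since $B\ge N^{1/100}$. A NOR or NAND circuit is a $\cU$ circuit of the same size, so the lower bound applies to those models too.
\end{proof}

\begin{proof}[Proof of the Main Corollary]
If any run of the reduction on $\varphi$ produces a no-instance, then $\varphi$ is certainly unsatisfiable. If $\varphi$ is unsatisfiable, each run does so with probability at least $1/2$.

For the first item, repetition gives an oracle algorithm for SAT with exponentially small error whose negative answers are always right. After a positive answer, use self-reducibility to search for a satisfying assignment. Accept if one is found, and start again otherwise. This has zero error and expected polynomial time.

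For the second, suppose $\UMCSP\in\coNP$. The coins of the reduction and a certificate that $CC(F)>\theta$ then certify unsatisfiability, so $\NP=\coNP$. The converses in both items hold because $\UMCSP\in\NP$. The third item follows because $N$ is polynomial in $|\varphi|$.
\end{proof}

\appendix

\section{Circuits}\label{app:circuits}

Since negations are free, every OR gate can be replaced by an AND gate. So a circuit of size $S$ on $n\ge1$ variables is a sequence $g_1,\dots,g_S$, where each $g_j$ is a conjunction of possibly negated variables and possibly negated earlier gates. The empty conjunction is $1$. The output is a gate or its negation.

A circuit is \emph{normalized} if no gate is identically $0$. Every function with $CC(f)\le S$ has a normalized circuit with exactly $S$ gates. To obtain one, replace each identically zero gate by an empty conjunction and negate all its uses, then pad with empty conjunctions.

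\begin{definition}[Frame and Wire Vector]
Let $\Omega=\{(i,j):1\le i<j\le S\}$, and call its elements \emph{cells}. For gate $j$ of a normalized circuit:
\begin{itemize}
\item $A_j$ is the conjunction of the variables and negated variables that $g_j$ reads;
\item the \emph{anchor} $z_j$ is the lexicographically first input with $g_j(z_j)=1$;
\item the \emph{sign vector} is $\sigma_j=(g_i(z_j))_{i<j}$.
\end{itemize}
The \emph{frame} consists of all $A_j$, all $\sigma_j$, and the choice of output. The \emph{wire vector} $W\in\{0,1\}^\Omega$ has $W_{ij}=1$ exactly when $g_j$ reads $g_i$ or $\neg g_i$.
\end{definition}

Everything that $g_j$ reads is true at its anchor. Therefore
\begin{equation}\label{eq:frame}
g_j=A_j\wedge\bigwedge_{i<j:\ W_{ij}=1}[\,g_i=\sigma_j(i)\,].
\end{equation}
The frame and wire vector thus determine the circuit. We also use \eqref{eq:frame} to define a circuit from a given frame and an \emph{arbitrary} vector in $\{0,1\}^\Omega$. That circuit need not be normalized.

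\begin{definition}[Deviation and Radius]
The \emph{deviation set} of gate $j$ on input $x$ is
\[
D_j(x)=\{i<j: g_i(x)\ne\sigma_j(i)\}.
\]
The \emph{radius} of gate $j$ is $d_j=\max\{|D_j(x)|:g_j(x)=1\}$. The \emph{total radius} of the circuit is $\sum_jd_j$.
\end{definition}

In these terms, \eqref{eq:frame} says
\begin{equation}\label{eq:gate}
g_j(x)=1\iff A_j(x)=1\ \text{ and }\ W_{ij}=0\text{ for all }i\in D_j(x).
\end{equation}

\section{Structural Properties of Nearly Full Circuits}\label{app:structure}

In this appendix and the next, all implied constants are absolute.

\begin{definition}[Full Family]
Let $S\ge2$ and $\Delta$ be integers with $n+\log S\le\Delta\le S$. A set $\cF$ of Boolean functions on $n$ variables is \emph{$(S,\Delta)$-full} if $CC(F)\le S$ for all $F\in\cF$ and $|\cF|\ge2^{\binom S2-\Delta S}$.
\end{definition}

\subsection{Small Radii and Few Frames}

\begin{lemma}\label{lem:radius}
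If $\Delta\ge n+\log S$, at most $2^{|\Omega|-2\Delta S}$ normalized circuits of size $S$ have total radius at least $7\Delta S$.
\end{lemma}

\begin{proof}
Choose the radii, in at most $S^S$ ways, and then the gates in order. For gate $j$, choose $A_j$, the anchor $z_j$, and an input $x_j$ attaining the radius. There are at most $3^n2^n2^n=12^n$ choices. The earlier gates now determine $\sigma_j$ and the set $D_j(x_j)$, which must have size $d_j$. By \eqref{eq:gate}, gate $j$ reads no gate in this set. At most $2^{j-1-d_j}$ choices remain for its wires. Including the output, the number of circuits is at most
\[
2S\,(12^nS)^S\,2^{|\Omega|-7\Delta S}\le2^{5\Delta S}\,2^{|\Omega|-7\Delta S}.\qedhere
\]
\end{proof}

Written out in full, the sign vectors take $|\Omega|$ bits. A small total radius makes them much cheaper.

\begin{lemma}\label{lem:signs}
Let $\Gamma\ge1$. Over all normalized circuits of size $S$ and total radius at most $\Gamma$, the tuple $(\sigma_1,\dots,\sigma_S)$ takes at most $2^{O(S\sqrt\Gamma\log S)}$ values.
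\end{lemma}

\begin{proof}
Call a gate \emph{wide} if its radius exceeds $\sqrt\Gamma$. At most $\sqrt\Gamma$ gates are wide. Fix $j$, and let $i<j$ be the last gate that is not wide and has $g_i(z_j)=1$.

Then $|D_i(z_j)|\le\sqrt\Gamma$, so $\sigma_j$ and $\sigma_i$ differ in at most $\sqrt\Gamma$ of the first $i-1$ positions. After position $i$, the vector $\sigma_j$ has ones only at wide gates. Hence $\sigma_j$ is obtained by padding $\sigma_i$ with zeros and flipping at most $2\sqrt\Gamma+1$ bits. If there is no such $i$, then $\sigma_j$ has at most $\sqrt\Gamma$ ones. In all, given $\sigma_1,\dots,\sigma_{j-1}$, there are at most $S(S+1)^{2\sqrt\Gamma+1}$ possibilities for $\sigma_j$.
\end{proof}

\subsection{From Circuits to Data Structures}

\begin{theorem}[Structure Theorem]\label{thm:structure}
Let $\cF$ be $(S,\Delta)$-full. There are a subfamily $\cF^*\subseteq\cF$, a normalized size-$S$ circuit for each $F\in\cF^*$, a set $\Omega^*\subseteq\Omega$, and positive integers
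\[
r=O(S^{3/2}\Delta^{1/2}\log S),\qquad t=O(\Delta\log S)
\]
such that:
\begin{enumerate}
\item all these circuits have the same frame;
\item $|\cF^*|\ge2^{|\Omega|-r}$ and $|\Omega^*|\ge|\Omega|-S^2/8-r$;
\item for every $F\in\cF^*$ and every input $x$, the following set, defined by the circuit for $F$, has at most $t$ elements:
\[
\Read_F(x)=\{(i,j)\in\Omega^*: g_j(x)=1,\ i\in D_j(x)\}.
\]
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{Fixing the frame.}
Choose one normalized size-$S$ circuit for each $F\in\cF$. By Lemma~\ref{lem:radius}, at least half of them have total radius below $7\Delta S$. Discard the others. Call a gate \emph{narrow} if its radius is at most $56\Delta$. In each remaining circuit, at most $S/8$ gates are not narrow.

Classify the circuits by their frame and their set of narrow gates. By Lemma~\ref{lem:signs}, the number of classes is at most
\[
3^{nS}\cdot2^{O(S\sqrt{\Delta S}\log S)}\cdot2S\cdot2^S .
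\]
Since $n\le\Delta\le S$, some class $\cF_1$ has size at least $2^{|\Omega|-r_1}$, for a positive integer $r_1=O(S^{3/2}\Delta^{1/2}\log S)$. Let $\Omega_1$ consist of the cells $(i,j)$ with $j$ narrow in this class. Then $|\Omega_1|\ge|\Omega|-S^2/8$.

\medskip\noindent\emph{Few possible read sets.}
For $F\in\cF_1$, put
\[
R_F(x)=\{(i,j)\in\Omega_1: g_j(x)=1,\ i\in D_j(x)\}.
\]
By \eqref{eq:gate}, the wire vector of $F$ vanishes on $R_F(x)$.

If no narrow gate outputs $1$ on $x$, then $R_F(x)$ is empty. Otherwise, let $j$ be the last one that does. The pair $(j,D_j(x))$ and the common vector $\sigma_j$ determine $g_1(x),\dots,g_j(x)$. These values, the common sign vectors, and the common set of narrow gates determine $R_F(x)$. Also $|D_j(x)|\le56\Delta$. So all the sets $R_F(x)$, over all $F\in\cF_1$ and all $x$, lie in one collection $\mathcal A$ of size at most $2^L$, for an integer $L=O(\Delta\log S)$.

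\medskip\noindent\emph{Removing large read sets.}
Set $t=2(L+1)$. For each $F\in\cF_1$, start with $P=\emptyset$. While some $x$ has $|R_F(x)\setminus P|>t$, take the first such $x$ and add all of $R_F(x)$ to $P$. This assigns to $F$ a finite sequence of members of $\mathcal A$.

Give each sequence in $\mathcal A^T$ the weight $2^{-(L+1)T-1}$. Over all $T\ge0$, these weights sum to at most $1$. So some sequence is assigned to a fraction of $\cF_1$ that is at least its weight. Let $T$ be its length, $P$ its union, and $\cF^*$ the set of functions assigned to it.

Functions in $\cF^*$ have distinct wire vectors, and all of these vanish on $P$. Hence
\[
2^{|\Omega|-r_1-(L+1)T-1}\le|\cF^*|\le2^{|\Omega|-|P|}.
\]
Each step added more than $t$ cells, so
\[
2(L+1)T\le|P|\le r_1+1+(L+1)T.
\]
Thus $(L+1)T\le r_1+1$. With $r=2(r_1+1)$, we get $|P|\le r$ and $|\cF^*|\ge2^{|\Omega|-r}$. Take $\Omega^*=\Omega_1\setminus P$. Then $\Read_F(x)=R_F(x)\setminus P$, and the stopping condition gives the third item.
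\end{proof}

The set $\Read_F(x)$ is a certificate for the value $F(x)$, in the following sense.

\begin{lemma}\label{lem:certificate}
Let $F\in\cF^*$ have wire vector $W$, and let $x$ be an input. Suppose $W'\ge W$ coordinatewise, and $W'$ agrees with $W$ outside $\Omega^*$ and on $\Read_F(x)$. Then the circuit with the common frame and vector $W'$ outputs $F(x)$ on $x$.
\end{lemma}

\begin{proof}
We show by induction on $j$ that gate $j$ has the same value on $x$ in both circuits. By the inductive hypothesis, its deviation set is $D_j(x)$ in both. If $g_j(x)=0$, then $A_j(x)=0$ or $W_{ij}=1$ for some $i\in D_j(x)$. Either reason persists under $W'$. If $g_j(x)=1$, then each cell $(i,j)$ with $i\in D_j(x)$ has $W_{ij}=0$, and lies outside $\Omega^*$ or in $\Read_F(x)$. So $W'_{ij}=0$ as well, and the gate still outputs $1$.
\end{proof}

\section{A Lower Bound Beyond Counting}\label{app:lower}

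We now show that a full family cannot encode its information in blocks with large distance. Following G\'al and Miltersen \cite{GM07}, we erase a few cells at random. The erasure must destroy information because the family is so large. On the other hand, the distance lets us correct most of the damage.

\begin{theorem}\label{thm:lower}
There are absolute constants $c_2>0$ and $S_0$ with the following property. Let $\cF$ be $(S,\Delta)$-full with $S\ge S_0$, and let $0<\delta\le1$. For each $k\in[M]$, let $b_k$ be a map defined on $\cF$, and let $\mu_k$ be a probability distribution supported on at most $Q$ inputs. Assume that
\begin{enumerate}
\item if $b_k(F)\ne b_k(F')$, then $\Pr_{x\sim\mu_k}[F(x)\ne F'(x)]\ge\delta$;
\item each value of $b=(b_1,\dots,b_M)$ is taken by at most $2^{S^2/16}$ members of $\cF$;
\item $Q\Delta\le S^{1/10}$.
\end{enumerate}
Then $\Delta\log^2S\ge c_2\,\delta S^2/M$.
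\end{theorem}

\begin{proof}
Take $\cF^*,\Omega^*,r,t$ from Theorem~\ref{thm:structure}. Let $F$ be uniform in $\cF^*$, let $W$ be its wire vector, and write $b=b(F)$. Since $W$ determines $F$, it determines $b$, and its Shannon entropy satisfies $H(W)\ge|\Omega|-r$.

Independently of $F$, form $E\subseteq\Omega^*$ by including each cell independently with probability $p=1/(Q^2t)$. Write $\bar E=\Omega\setminus E$. By the third assumption, $Q^2t=O(S^{1/5}\log S)$ and $r=O(S^{31/20}\log S)$. Hence
\begin{equation}\label{eq:small}
r+\log S=o(pS^2)\qquad\text{as }S\to\infty,
\end{equation}
uniformly in the other parameters.

\medskip\noindent\emph{The erasure hides much of $b$.}
For fixed $E$ we have $H(W_{\bar E})\le|\Omega|-|E|$. Averaging over $E$ gives
\[
H(W\mid W_{\bar E},E)\ge p|\Omega^*|-r.
\]
Order the cells arbitrarily. For fixed $E$, the chain rule and the fact that conditioning does not increase entropy give
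\[
H(W\mid W_{\bar E},b)\le\sum_{\omega\in E}H(W_\omega\mid W_{<\omega},b).
\]
Each cell lies in $E$ with probability at most $p$. Averaging and using the second assumption, we get
\[
H(W\mid W_{\bar E},b,E)\le p\,H(W\mid b)\le pS^2/16.
\]
Because $b$ is a function of $W$, subtracting the two averaged bounds yields
\begin{equation}\label{eq:hidden}
H(b\mid W_{\bar E},E)\ge p\left(\binom S2-\frac{S^2}8-r-\frac{S^2}{16}\right)-r\ge\frac{pS^2}4 .
\end{equation}
The last step holds for large $S$ by \eqref{eq:small}.

\medskip\noindent\emph{A short hint recovers $b$.}
For $k\in[M]$, let $C_k$ be the union of $\Read_F(x)$ over the support of $\mu_k$. Then $|C_k|\le Qt$. Call a cell $\omega$ \emph{heavy for $k$} if
\[
\Pr_{x\sim\mu_k}[\omega\in\Read_F(x)]\ge\delta/2 .
\]
At most $2t/\delta$ cells are heavy for $k$. These notions depend on $F$ but not on $E$.

Let $J_k=\emptyset$ if $E\cap C_k$ is a single cell that is not heavy for $k$. Otherwise let $J_k=E\cap C_k$. Every cell of $J_k$ is erased, and it is either heavy for $k$ or accompanied by a second erased cell of $C_k$. So
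\[
\EE|J_k|\le\frac{2pt}\delta+(pQt)^2=\frac{2pt}\delta+pt\le\frac{3pt}\delta .
\]
The hint is $J=\bigcup_kJ_k$.

We claim that $E$, $W_{\bar E}$, and $J$ determine $b$. From them, form the vector $W'$ that equals $W$ on $\bar E$, is $0$ on $J$, and is $1$ on $E\setminus J$. As $W$ vanishes on $J$, we have $W'\ge W$. Let $G$ be the function computed by $W'$ with the common frame. By Lemma~\ref{lem:certificate}, $G(x)=F(x)$ unless $\Read_F(x)$ meets $E\setminus J$. For each $k$, the set $C_k\cap(E\setminus J)$ is empty or a single cell that is not heavy for $k$. Thus
\[
\Pr_{x\sim\mu_k}[G(x)\ne F(x)]<\delta/2 .
\]
By the first assumption and the triangle inequality, every member of $\cF$ at $\mu_k$-distance less than $\delta/2$ from $G$ has the same value of $b_k$ as $F$. So $G$ determines every $b_k(F)$, proving the claim.

Listing the cells of $J$, followed by an end marker, is a prefix-free code of length $O((|J|+1)\log S)$. Therefore
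\[
H(b\mid W_{\bar E},E)\le H(J)=O\!\left(\Big(\frac{Mpt}\delta+1\Big)\log S\right).
\]
Compare this with \eqref{eq:hidden}, and absorb the term $O(\log S)$ using \eqref{eq:small}. We obtain $\delta S^2/M=O(t\log S)=O(\Delta\log^2S)$.
\end{proof}

\section{Instances of Small Value Require Large Circuits}\label{app:sound}

We return to the notation of Section~\ref{sec:reduction}. Throughout this appendix, the instance has value at most $1/\gamma$.

\subsection{The Distance Between Records}

The first lemma is the usual decoding argument for Label Cover \cite{ABSS97}.

\begin{lemma}\label{lem:weight}
Let $f\in Z$ have $\beta(f)=1$. For a uniform edge $e=(u,v)$ and a uniform $\alpha\in\Sigma$, we have $\Pr[f(u,\alpha)=1]\ge\gamma/m$.
\end{lemma}

\begin{proof}
Let $L_u=\{\alpha:f(u,\alpha)=1\}$, a set of odd size. For each $v\in V$, the sums in item~3 of Definition~\ref{def:pseudo} add up over $\alpha'$ to $\beta(f)=1$, by item~1. Choose $\lambda(v)$ to be a label whose sum is $1$. Then for every edge $e=(u,v)$, some label in $L_u$ is mapped by $\pi_e$ to $\lambda(v)$.

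Now choose each $\lambda(u)$ uniformly from $L_u$. Edge $e$ is satisfied with probability at least $1/|L_u|$. By convexity,
\[
1/\gamma\ge\EE_e\big[1/|L_u|\big]\ge1/\EE_e|L_u| .
\]
So $\EE_e|L_u|\ge\gamma$, as required.
\end{proof}

Let $\mu$ choose a uniform column query with probability $1/2$ and a uniform band query with probability $1/2$.

\begin{lemma}\label{lem:distance}
A record is determined by its answers to all queries. Two records with different messages give different answers with $\mu$-probability at least $\delta=\delta_0\gamma/(2B)$.
\end{lemma}

\begin{proof}
The map $\Enc$ is injective, so the column queries determine the message. Every $u\in U$ has an edge, so the band queries determine all the pseudo-labelings.

For the second statement, by linearity it suffices to consider one record with some $b^{\rho,c}\ne0$, and to bound the probability of the answer $1$.

If $\Phi b^{\rho,c}=0$, then $b^{\rho,c}$ has more than $\gamma$ ones. More than $\gamma$ message columns are then nonzero. A uniform column query has answer $1$ with probability at least $\delta_0\gamma/B$.

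Otherwise $\beta(f_j^{\rho,c})=1$ for some $j$. A uniform band query selects band $\rho$ with probability $m/B$. Since $\alpha+c$ is uniform, Lemma~\ref{lem:weight} shows that the vector being encoded is then nonzero with probability at least $\gamma/m$. The answer is $1$ with probability at least $(m/B)(\gamma/m)\delta_0=\delta_0\gamma/B$.
\end{proof}

\subsection{Soundness of the Reduction}

\begin{proof}[Proof of Theorem~\ref{thm:sound}]
Let $M$ be the number of sampled records. There are exactly $MB^2$ unordered pairs of addresses in different groups, so $M\le s^2/(2B^2)$. The records supply one random bit for each of these pairs. The bits $Y_{a,a'}$ supply one for each other pair, except for at most $(s/B^2)\cdot3B^3=3Bs$ conflicting pairs. By Lemma~\ref{lem:distance}, $F$ determines all the sampled data. So $F$ is uniform on a set of at least $2^{\binom s2-3Bs}$ functions.

Put $S=s+CB\log s$, and let $\cF$ be the set of possible outputs with $CC(F)\le S$. Suppose for contradiction that $\Pr[F\in\cF]>2^{-B}$. Since $\binom S2-\binom s2\le(S-s)S$, the family $\cF$ is $(S,\Delta)$-full for
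\[
\Delta=CB\log s+4B .
\]
For each index $k=(a,g)$ of a record, let $b_k(F)$ be the message of $X_{a,g}$. Let $\mu_k$ be the distribution of $(a,a',q_1,q_2)$, where $a'$ is the first address of group $g$ and $(q_1,q_2)\sim\mu$. Its support has size $Q=O(B^2)$. We check the assumptions of Theorem~\ref{thm:lower} for large $m$.
\begin{enumerate}
\item The distance assumption holds with $\delta=\delta_0\gamma/(2B)$, by Lemma~\ref{lem:distance}.
\item Once all messages are fixed, the number of free bits is at most
\[
MB\kappa+sB^2\le s^2/(2m)+sB^2\le S^2/16 .
\]
\item We have $Q\Delta=O(CB^3\log B)\le B^4\le S^{1/10}$.
\end{enumerate}
The theorem gives
\[
\Delta\log^2S\ \ge\ c_2\,\delta\cdot2B^2\ =\ c_2\delta_0\,B(\log m)^4 .
\]
The left side is $O(CB(\log m)^3)$. This is a contradiction for large $m$.
\end{proof}

\section{Satisfiable Instances Have Small Circuits}\label{app:complete}

Throughout this appendix, $\lambda$ is a labeling that satisfies every edge.

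\subsection{A Sparse Basis for Records}

\begin{lemma}\label{lem:sparse}
There are a linear bijection $\psi$ from $\cV$ to the binary arrays on the grid, and a set $K(q)$ of grid positions for each possible value $q$ of $q_1$ or $q_2$, such that for every query $(q_1,q_2)$:
\begin{enumerate}
\item its answer on any record $X$ is the parity of $\psi(X)$ over $K(q_1)\cap K(q_2)$, and
\item $K(q_1)\cap K(q_2)$ lies in a window.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\beta(f^\lambda)=1$, each pseudo-labeling of a record can be written uniquely as
\begin{equation}\label{eq:split}
f_j^{\rho,c}=\tilde f_j^{\rho,c}+(\Phi b^{\rho,c})_j\,f^\lambda,\qquad\tilde f_j^{\rho,c}\in Z_0 .
\end{equation}
Fix a basis of $Z_0$. In row $(\rho,c)$, let $\psi$ place $b^{\rho,c}$ in the message columns and the coordinates of $\tilde f_1^{\rho,c},\dots,\tilde f_h^{\rho,c}$ in the auxiliary columns. This is a linear bijection.

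A column query $(i,y)$ is a linear form in column $i$ whose coefficients depend only on $y$. Let $K(i)$ be that column, and let $K(y)$ be the union of the rows with coefficient $1$.

Consider a band query $(\rho,(e,\alpha,y))$ with $e=(u,v)$. We have $f^\lambda(u,\alpha+c)=0$ unless $c=\lambda(u)-\alpha$. By \eqref{eq:split}, the answer is therefore a linear form in the auxiliary positions of band $\rho$ and the message positions of the single row $(\rho,\lambda(u)-\alpha)$. These positions form a window. The coefficient of position $((\rho,c),i)$ depends on $c$, $i$, and $(e,\alpha,y)$, but not on $\rho$. Let $K(\rho)$ be band $\rho$. Let $K(e,\alpha,y)$ consist of the positions, in all bands, whose coefficient is $1$.
\end{proof}

\begin{lemma}\label{lem:color}
The grid can be colored with $2B$ colors so that no window contains a color twice.
\end{lemma}

\begin{proof}
Number the rows $0,\dots,B-1$. Give the message position in row $\ell$ and column $i$ the color $\ell+i\bmod B$. Within each band, give the $m\kappa\le B$ auxiliary positions distinct colors from a second set of $B$ colors.
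\end{proof}

\subsection{Completeness of the Reduction}

\begin{proof}[Proof of Theorem~\ref{thm:complete}]
For addresses $a<w$, define the \emph{stored bit}
\[
\mathrm{bit}(a,w)=
\begin{cases}
\psi(X_{a,\grp(w)})_{\pos(w)}&\text{if }\grp(a)<\grp(w),\\
Y_{a,w}&\text{if }\grp(a)=\grp(w).
\end{cases}
\]
Call an input $(a,a',q_1,q_2)$ \emph{valid} if it falls under one of the first two cases in the definition of $F$. A valid input \emph{selects} two sets $K_1,K_2$ of grid positions. In the first case they are $K(q_1)$ and $K(q_2)$. In the second they are the row and the column of $\pos(a')$. The collection $\mathcal K$ of all sets that can be selected has size $O(B)$. Put
\[
R=\{w:\grp(w)=\grp(a'),\ \pos(w)\in K_1\cap K_2\},
\]
so that $R=\{a'\}$ in the second case. Let $\tau$ be the most significant bit position at which $a$ and $a'$ differ. Every valid input has three properties.
\begin{itemize}
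\item[(a)] We have $a_\tau=0$, and each $w\in R$ has $w>a$ and $w_\tau=1$. In the first case, this is because $\tau$ is one of the bits naming the group.
\item[(b)] $F(a,a',q_1,q_2)=\bigoplus_{w\in R}\mathrm{bit}(a,w)$, by Lemma~\ref{lem:sparse}.
\item[(c)] For $w'<w$ in $R$, we have $\mathrm{bit}(w',w)=1$, because their positions conflict.
\end{itemize}
We build the circuit in three parts.

\medskip\noindent\emph{Control.}
Compute the indicator of each possible value of $q_1$, of $q_2$, of the row of $\pos(a')$, and of its column. This takes $O(B)$ gates. With $O(B+\log^2s)$ more, compute which case of $F$ applies, the indicator $[\tau=i]$ for each bit position $i$, and the indicator that $K$ is selected for each $K\in\mathcal K$.

Next compute the following \emph{blockers}, at one gate each. Every blocker is attached to a fixed set of addresses. Here $i$ and $\ell$ range over bit positions, $\nu$ over $\{0,1\}$, and $K$ over $\mathcal K$.
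\begin{center}
\begin{tabular}{ll}
Blocker & Attached to each $w$ with\\\hline
$[\tau=i]\wedge[a_\ell\ne\nu]$ & $w_i=0$ and $w_\ell=\nu$\\
$[\tau=i]\wedge[a'_\ell\ne\nu]$, for $\ell$ a bit naming the group & $w_i=1$ and $w_\ell=\nu$\\
$[\tau=i]\wedge[K\text{ is selected}]$ & $w_i=1$ and $\pos(w)\notin K$
\end{tabular}
\end{center}
There are $O(B\log s)$ blockers. Say that $w$ is \emph{unblocked} if all blockers attached to it are $0$. On a valid input, only blockers with $i=\tau$ can be $1$. Among addresses with $w_\tau=0$, the first line leaves exactly $a$ unblocked. Among those with $w_\tau=1$, the other two lines leave exactly $R$ unblocked, by (a).

\medskip\noindent\emph{Storage.}
For each address $w$ in increasing order, create one gate $G_w$. It is the NOR of the blockers attached to $w$ and of all $G_{w'}$ with $w'<w$ and $\mathrm{bit}(w',w)=0$. This uses $s$ gates.

On a valid input, $G_w=0$ for $w\notin R\cup\{a\}$. Since $a$ is the first unblocked address, $G_a=1$. By (c), no wire joins two gates of $R$. So for $w\in R$, the gate $G_w$ is $0$ exactly when it reads $G_a$. That is, $G_w=\mathrm{bit}(a,w)$.

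\medskip\noindent\emph{Output.}
For each bit position $i$ and each color $\chi$ from Lemma~\ref{lem:color}, let $O_{i,\chi}$ be the OR of all $G_w$ such that $w_i=1$ and $\pos(w)$ has color $\chi$. Let
\[
O_\chi=\bigvee_i\big([\tau=i]\wedge O_{i,\chi}\big).
\]
On a valid input, $O_\chi=O_{\tau,\chi}$. By (a), this gate does not read $G_a$, and it reads $G_w$ for every $w\in R$ of color $\chi$. There is at most one such $w$. By (b), the parity of the $2B$ values $O_\chi$ equals $F$. Compute this parity with $O(B)$ gates, and AND it with the indicator of validity. The result is correct on all inputs, and the circuit has $s+O(B\log s)$ gates.

\medskip\noindent\emph{NOR and NAND circuits.}
The $s$ storage gates are already NOR gates. They are read without negation, and only by NOR and OR gates, so their complements are never needed. Provide every variable and every other gate in both polarities, using $O(1)$ NOR gates for each. This gives a NOR circuit of size $s+O(B\log s)$. Replacing every NOR by NAND computes the dual function, and $n+1$ more gates negate the inputs and the output. Choose $c_1$ large enough for all three models.
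\end{proof}

\end{document}
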